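\documentclass[12pt]{elsarticle}
\usepackage{amsthm,amsmath,amssymb}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}
\title{Horn's problem for indefinite Hermitian forms under *congruence and signed hives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A.~Klyachko [Linear Algebra Appl. 319 (2000) 37--59] and A.~Knutson and T.~Tao [J. Amer. Math. Soc. 12 (1999) 1055--1090] determined the possible relative eigenvalues of three positive definite Hermitian forms: their logarithms are the boundary slopes of hives. We solve this problem for three nonsingular Hermitian forms of arbitrary size and arbitrary signatures, for which eigenvalues may be negative or nonreal and real eigenvalues have signs. The answer is given by signed hives; that is, by concave functions on triangulations of a lattice triangle whose vertices are labelled by inertia indices. For simple eigenvalues, this determines which three *congruence classes contain matrices $H_1+iH_2$, $H_2+iH_3$, $H_3+iH_1$ with Hermitian $H_1,H_2,H_3$.
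\end{abstract}

\begin{keyword}
Sesquilinear forms\sep *Congruence\sep Horn's problem\sep Hives\sep Real plane curves

\MSC 15A21\sep 15A42\sep 15A63\sep 14P25
\end{keyword}

\maketitle

\section{Introduction}

A square complex matrix is uniquely written as $A=H+iK$ with Hermitian $H$ and $K$, and a *congruence transformation $S^*AS$ acts on both of them. Thus, the *congruence canonical form of $A$ records the relative position of two Hermitian forms. Dmytryshyn, Futorny, and Sergeichuk \cite{DFS} gave a normal form of all matrices near $A$, which is a tool for studying how this position changes under small perturbations (see \cite{FKS}).

Suppose now that the perturbation is not small: $K$ is replaced by a form $K'$ whose position relative to $K$ is known. Which canonical forms can $H+iK'$ have? In symmetric terms, one asks for the relations between the invariants of the pairs
\begin{equation}\label{three}
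(H_1,H_2),\qquad (H_2,H_3),\qquad (H_3,H_1)
\end{equation}
formed from three nonsingular Hermitian matrices. They cannot be read from a canonical form of the triple, since the classification of triples is a wild problem.

For positive definite $H_1,H_2,H_3$, this is the multiplicative Horn problem on the singular values of a product. It was solved
\begin{itemize}
\item by Klyachko \cite{Kl}, who proved that it is equivalent to the problem on the eigenvalues of a sum of Hermitian matrices, together with Knutson and Tao \cite{KT}, who described these eigenvalues by hives.
\end{itemize}
Related results were obtained
\begin{itemize}
\item by Speyer \cite{Sp}, who derived hives from the topology of the curve $\det(x_1H_1+x_2H_2+x_3H_3)=0$, using Klyachko's theorem;
\item for polygons in Riemannian symmetric spaces by Kapovich, Leeb, and Millson \cite{KLM};
\item for sums of matrices that are selfadjoint in an indefinite form and lie in an invariant convex cone, by Foth \cite{Fo} and Paradan \cite{Par};
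\item for products of elliptic elements of $PU(n,1)$ by Marc-Zwecker \cite{MZ}, with an explicit answer for $n=2$.
\end{itemize}

If the forms are indefinite, then the eigenvalues of the pairs \eqref{three} can be negative or nonreal, each real eigenvalue has a sign, and the signs can alternate arbitrarily. The solution set is no longer convex. We prove the following:
\begin{itemize}
\item prescribed eigenvalues and signs are realized by pairs \eqref{three} if and only if they form the boundary of a \emph{signed hive} (Theorem \ref{main}); there are no restrictions on the size, signatures, or multiplicities;
\item consequently, the logarithms of the moduli of the eigenvalues fill a finite union of rational polyhedral cones, and the arguments of the nonreal eigenvalues play no role (Corollary \ref{cor}).
\end{itemize}
If the eigenvalues of a pair are simple, then the data that we prescribe determine its *congruence class. For a multiple eigenvalue we prescribe its algebraic multiplicity and, if it is real, its total sign; we do not prescribe the sizes of its Jordan blocks.

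We state the main theorem in Section \ref{s2} and reduce it to a theorem about real plane curves in Section \ref{s3}. The idea of combining Vinnikov's determinantal representations \cite{Vin} with Viro's patchworking \cite{Viro} is due to Speyer \cite{Sp}. In the definite case it gives the answer up to a bounded error, which Speyer removes by means of Klyachko's theorem. We construct a substitute for that theorem in Section \ref{s4} by scaling the periods of a differential on the curve. Periods of this kind were used as coordinates on the space of Harnack curves by Kenyon and Okounkov \cite{KO}. The proof is completed in Section \ref{s5}.

\section{The main theorem in terms of matrices}\label{s2}

By a \emph{pair} we mean a pair $(H,K)$ of nonsingular Hermitian matrices of the same size. Its \emph{eigenvalues} are those of $H^{-1}K$. We denote by $\nu(H)$ the number of negative eigenvalues of $H$.

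\begin{definition}
Pairs $(H,K)$ and $(H',K')$ are \emph{isospectral} if the polynomial $\det(xH+yK)$ is a positive multiple of $\det(xH'+yK')$ and
\[
\nu(xH+yK)=\nu(xH'+yK')
\]
for all real $x,y$ at which these determinants are nonzero.
\end{definition}

We call the pairs
\begin{equation}\label{elem}
([a],[b])\quad (a,b\in\mathbb R\setminus 0),\qquad
\left(\begin{bmatrix}0&1\\1&0\end{bmatrix},
\begin{bmatrix}0&\lambda\\\bar\lambda&0\end{bmatrix}\right)\quad(\lambda\in\mathbb C\setminus0)
\end{equation}
\emph{elementary}; their \emph{exponents} are $\log|b/a|$ and $\log|\lambda|$.

The following facts are immediate from the canonical form of pairs \cite{HS,LR}. The jump of $\nu$ at a real eigenvalue is, up to sign, the signature of $H$ on its root subspace. Hence two pairs are isospectral exactly when they have the same eigenvalues, with the same algebraic multiplicities and the same such signatures. Each pair is isospectral to a direct sum of elementary pairs. This sum is unique up to permuting summands, multiplying $([a],[b])$ by a positive number, conjugating $\lambda$, and exchanging a $2\times2$ summand with real $\lambda$ for $([1],[\lambda])\oplus([-1],[-\lambda])$. If the eigenvalues are simple or $H$ is definite, then $(H,K)$ and $(H',K')$ are isospectral if and only if $H+iK$ and $H'+iK'$ are *congruent.

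Define the triangle
\[
\Delta:=\{m\in\mathbb R^3\,|\,m_1,m_2,m_3\ge0,\ m_1+m_2+m_3=n\}
\]
with corners $ne_1,ne_2,ne_3$. Let $\cal T$ be its triangulation with integer vertices. A function $h:\Delta\to\mathbb R$ is \emph{concave on $\cal T$} if it is concave and is affine on each triangle. It is \emph{strictly concave on $\cal T$} if, moreover, these affine functions are distinct. We say that $\cal T$ is \emph{admissible} if it has a strictly concave function and each integer point of $\Delta$ is a vertex or the midpoint of an edge. An edge with integer midpoint is called \emph{long}. Thus, long edges have lattice length $2$ and the other edges have length $1$.

\begin{definition}\label{hive}
A \emph{signed hive} of order $n$ consists of an admissible triangulation $\cal T$, a function $h$ that is concave on $\cal T$, and integer \emph{labels} $\iota(m,\varepsilon)$, given for all vertices $m$ and all $\varepsilon\in\{\pm1\}^3$, such that
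\begin{itemize}
\item[(i)] $\iota(m,-\varepsilon)=n-\iota(m,\varepsilon)$ and
$(-1)^{\iota(m,\varepsilon)}=\varepsilon^m(-1)^{\iota(m,\mathbf 1)}$, in which $\varepsilon^m:=\varepsilon_1^{m_1}\varepsilon_2^{m_2}\varepsilon_3^{m_3}$ and $\mathbf 1:=(1,1,1)$;
\item[(ii)] $|\iota(m,\varepsilon)-\iota(m',\varepsilon)|\le1$ for each edge $mm'$, and $\iota(m,\varepsilon)=\iota(m',\varepsilon)$ if this edge is long.
\end{itemize}
\end{definition}

\begin{definition}
Let $(i,j)$ be $(1,2)$, $(2,3)$, or $(3,1)$, and let $ne_i=m^0,m^1,\dots,m^p=ne_j$ be the consecutive vertices of a signed hive on the side $(i,j)$ of $\Delta$. Let $(A_1,B_1),\dots,(A_p,B_p)$ be elementary pairs whose sizes are the lengths of the consecutive edges. Write
\[
D_l(\varepsilon):=\varepsilon_j(B_1\oplus\dots\oplus B_l)\oplus\varepsilon_i(A_{l+1}\oplus\dots\oplus A_p).
\]
The side \emph{carries this list} of elementary pairs if
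\begin{equation}\label{bd}
h(m^l)-h(m^0)=\log\left|\frac{\det D_l(\mathbf 1)}{\det D_0(\mathbf 1)}\right|,\qquad
\iota(m^l,\varepsilon)=\nu(D_l(\varepsilon))
\end{equation}
for all $l=0,\dots,p$ and all $\varepsilon$. The side \emph{carries a pair} if it carries a list whose direct sum is isospectral to that pair.
\end{definition}

The first equality in \eqref{bd} says that the exponents are the slopes of $h$ along the side; in particular, they weakly decrease. We can now state our main result.

\begin{theorem}\label{main}
Let three pairs of nonsingular Hermitian $n\times n$ matrices be given. There exist Hermitian matrices $H_1,H_2,H_3$ such that $(H_1,H_2)$, $(H_2,H_3)$, $(H_3,H_1)$ are isospectral to the given pairs if and only if there exists a signed hive of order $n$ whose sides $(1,2)$, $(2,3)$, $(3,1)$ carry these pairs.
\end{theorem}

For each $n$, there are finitely many triangulations and finitely many labelings that satisfy (ii) and \eqref{bd}. For each of them, the conditions on $h$ are homogeneous linear inequalities with integer coefficients. This gives the following corollary.

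\begin{corollary}\label{cor}
Let the three given pairs be direct sums of elementary pairs \eqref{elem} with nonreal $\lambda$'s. Fix the sizes of the summands and the signs of all $a$'s and $b$'s. Then the vectors of exponents for which $H_1,H_2,H_3$ exist form a finite union of closed rational polyhedral cones. This set does not depend on the arguments of the $\lambda$'s.
\end{corollary}

\begin{remark}
For positive definite pairs, signed hives are the hives of Knutson and Tao; i.e., $\cal T$ is the standard triangulation into $n^2$ equilateral triangles. Indeed, let $\iota_j(m)$ be the label for the vector $\varepsilon$ whose only negative entry is $\varepsilon_j$. The piecewise linear map $\Psi=(\iota_1,\iota_2,\iota_3)$ is the identity on the boundary of $\Delta$ and takes each triangle into a unit cube. Each coordinate projection of $\Psi$ has signed area $n^2/2$, each triangle contributes at most $1/2$, and there are at most $n^2$ triangles. Hence $\Psi$ maps every triangle onto a standard one preserving orientation, and so it is an isomorphism of triangulations. All triangles of $\cal T$ have minimal area, so those based on a side of $\Delta$ have their $n$ distinct apexes on the next lattice line. Removing one row after another, we find that $\cal T$ is standard. Conversely, the standard triangulation has the labels $\iota(m,\varepsilon)=\sum_{\varepsilon_j=-1}m_j$.
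\end{remark}

\emph{The plan of the proof is as follows.} A triple $H_1,H_2,H_3$ gives a real plane curve whose complementary regions are labelled by $\nu$. Curves with coefficients of widely different magnitudes are described by triangulations, and their labels become the labels of a signed hive. We show that one can pass from an arbitrary curve to such a curve, and back, multiplying all exponents by nearly the same number and keeping the labels on the coordinate lines.

\begin{example}
Let $n=2$, and let the given pairs be
\[
\bigl(\diag(1,-1),\ \diag(e^{a},-e^{-a})\bigr),\qquad a=a_1,a_2,a_3\in\mathbb R\setminus0 .
\]
At the corners of $\Delta$ we have $h=0$ and $\iota=1$. At the midpoint of the side $(i,j)$ we have $h=|a|$ and $\iota=1+(\varepsilon_i-\varepsilon_j)\sign(a)/2$. By (ii), two midpoints can be joined only if their $a$'s have opposite signs, which excludes the standard triangulation. In each of the other three triangulations, one midpoint is joined to the other two and to the opposite corner. Hence $H_1,H_2,H_3$ exist if and only if, after a permutation of the $a$'s,
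\[
\sign a_1=\sign a_2=-\sign a_3,\qquad |a_3|\ge|a_1|+|a_2|.
\]
This is the reversed triangle inequality of Lorentzian geometry. The solution set consists of six cones.
\end{example}

\section{The main theorem in terms of curves}\label{s3}

Throughout, $C$ and $c$ denote positive constants that may change from line to line. They depend only on $n$ unless other data have been fixed.

Let $P=\sum c_mx^m$ be a real form of degree $n$ in $x_1,x_2,x_3$. Write $\|P\|:=\max|c_m|$, and denote by $X_P\subset\mathbb{CP}^2$ its curve. We call $P$ \emph{transversal} if $X_P$ meets the three coordinate lines in $3n$ distinct points. Then $X_P$ is reduced and its singular points lie in the torus $x_1x_2x_3\ne0$. A \emph{solitary node} is a real singular point at which an affine equation of the curve has definite Hessian. We call $P$ \emph{mild} if it is transversal and all real singular points of $X_P$ are solitary nodes. This is an open condition.

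\begin{definition}
An \emph{index function} of a mild form $P$ is a locally constant function $\iota:\{x\in\mathbb R^3\,|\,P(x)\ne0\}\to\mathbb Z$ such that $\iota(-x)=n-\iota(x)$, $(-1)^{\iota}=\sign P$, and $\iota$ jumps by $\pm1$ across the nonsingular points of $P=0$.
\end{definition}

A \emph{net} is a matrix $M(x)=x_1H_1+x_2H_2+x_3H_3$ with Hermitian $H_j$. If $\det M$ is mild, then $\nu(M(x))$ is its index function.

Along a path of mild forms, the real curve changes by isotopies that preserve the coordinate lines and by births and deaths of small empty ovals away from these lines. Therefore,
\begin{equation}\label{cont}
\parbox{0.85\textwidth}{an index function can be continued along each path of mild forms without changing the ordered list of its values in any quadrant of a coordinate plane.}
\end{equation}

Fix three lists of elementary pairs $(A_l,B_l)$ with nonreal $\lambda$'s, one list of total size $n$ for each side $(i,j)$. Number all their members by $l=1,\dots,k$, and let $n_l$ be their sizes. We vary their exponents $r_l$ by multiplying $B_l$ by positive numbers. Let $\Omega$ be the $(k-1)$-dimensional convex cone of all $r=(r_1,\dots,r_k)$ that strictly decrease along each list and satisfy $\sum n_lr_l=0$.

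\begin{definition}
The \emph{family} $\cal P$ of these lists is the set of real forms $P$ with $|c_{ne_3}|=1$ for which there is $r=r(P)\in\Omega$ such that the restriction of $P$ to each coordinate plane $(i,j)$ is a positive multiple of the determinant of
\begin{equation}\label{sum}
\bigoplus\nolimits_l\,(x_iA_l+x_jB_l)\qquad\text{(the sum over the list $(i,j)$).}
\end{equation}
A form $P\in\cal P$ is \emph{compatible} if it is mild and has an index function that coincides on each coordinate plane with $\nu$ of \eqref{sum}.
\end{definition}

We consider only nonempty families. All $P\in\cal P$ are transversal. Such a form is determined by $r$ and by its $g:=(n-1)(n-2)/2$ interior coefficients, which are arbitrary. Thus,
\[
{\cal P}\simeq\Omega\times\mathbb R^g,\qquad N:=\dim{\cal P}=k-1+g.
\]
By \eqref{cont}, the compatible forms make up a union of connected components of the set of mild forms in $\cal P$.

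We call $\cal P$ \emph{generic} if it contains a nonsingular form and contains no form $\pm Q\bar Q$. Every family becomes generic after an arbitrarily small change of the arguments of its $\lambda$'s. Indeed, varying these arguments we obtain an open set of forms with $|c_{ne_3}|=1$, so the first condition holds on a dense open set of arguments. If $P=\pm Q\bar Q$, then all $n_l=2$. The product of the ratios $x_i/x_j$ over the roots of $Q$ on the three coordinate lines is $\pm1$, and so $\sum\pm\arg\lambda_l\in\pi\mathbb Z$.

\begin{theorem}\label{curves}
Let $\cal P$ be a generic family.

{\rm(a)} If $P\in\cal P$ is compatible, then some signed hive carries the three lists with exponents $r(P)$.

{\rm(b)} Let a signed hive with strictly concave $h$ and $h(ne_3)=0$ carry the three lists with exponents $r$. Then there are nonsingular compatible forms $P\in\cal P$ with $r(P)$ arbitrarily close to $r$ and
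\[
\log\|P\|\le C(1+\max|h|),
\]
in which $C$ depends only on $n$.
\end{theorem}

To return from curves to matrices, we need two lemmas. A \emph{Hermitian bundle} consists of
\begin{itemize}
\item a holomorphic vector bundle $\cal E$ of rank $n$ on $\mathbb{CP}^1$ with coordinate $t=x_1/x_2$;
\item perfect sesquilinear pairings $b:{\cal E}_t\times{\cal E}_{\bar t}\to\mathbb C$ such that $b(f,f')=\overline{b(f',f)}$ and $b(f(t),f'(\bar t))$ is holomorphic for holomorphic local sections $f,f'$;
\item a homomorphism $Y:{\cal E}\to{\cal E}\otimes{\cal O}(1)$ that is selfadjoint with respect to $b$.
\end{itemize}
Its \emph{determinant} is the form $\det(x_3-Y(x_1,x_2))$. Its \emph{inertia} at a real point $x$ that lies neither on the $x_3$-axis nor on the zero set of the determinant is $\nu$ of the Hermitian form $b((x_3-Y)\,\cdot\,,\cdot)$.

\begin{lemma}\label{bundle}
For each Hermitian bundle there is a net with the same inertia and, up to a nonzero real factor, the same determinant.
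\end{lemma}

\begin{proof}
If $\cal E$ is trivial, then $b$ is a constant matrix $H_3$, $Y$ is linear in $x_1,x_2$, and $H_3(x_3-Y)$ is the required net. We reduce to this case.

The nilpotent part of $Y$ over $\mathbb C(t)$ is selfadjoint. Its weight filtration defines $Y$-invariant subbundles $W_j$ such that $W_j^\perp=W_{-j-1}$ and the nilpotent part maps $W_j$ into $W_{j-2}$. The graded bundle $\bigoplus W_j/W_{j-1}$ is Hermitian and has the same determinant. It has the same inertia, which for both bundles equals the rank of $W_{-1}$ plus the inertia of $W_0/W_{-1}$. Thus, we may assume that $Y$ is diagonalizable at all but finitely many points.

The pairing shows that $\deg{\cal E}=0$. If $\cal E$ is not trivial, then it has a section $f_0\ne0$ that vanishes at $\infty$. Choose a nonreal point $p$ such that $f_0(p)\ne0$ and $Y(\bar p)$ is diagonalizable. Choose an eigenvector $e\in{\cal E}_{\bar p}$ with $b(f_0(p),e)\ne0$. Let ${\cal E}'$ be the bundle whose local sections are those sections $f$ of $\cal E$ that may have a simple pole at $\bar p$ with residue in $\mathbb Ce$ and that satisfy $b(f(p),e)=0$. Then $Y$ acts on ${\cal E}'$, $b$ is perfect on it, and the determinant and inertia are unchanged.

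Let $f$ be a global section of ${\cal E}'$ that vanishes at $\infty$. The rational function $b(f(t),f_0(\bar t))$ has a double zero at $\infty$ and at most one simple pole, so it is zero. Hence $f$ has no pole at $\bar p$; i.e., it is a section of $\cal E$. Since $f_0$ is not a section of ${\cal E}'$, the dimension of the space of sections that vanish at $\infty$ has decreased. Repeating this step, we obtain a trivial bundle.
\end{proof}

Part (a) of the next lemma is a form of Vinnikov's theorem \cite{Vin}.

\begin{lemma}\label{nets}
{\rm(a)} Let $\iota$ be an index function of a nonsingular transversal form $P$. Then there is a net $M$ with $\det M=P$ and $\nu(M(x))=\iota(x)$.

{\rm(b)} Let $M_1,M_2,\dots$ be nets with $\det M_s\to P$ and $P(0,0,1)\ne0$. Let $\Sigma$ be a finite nonempty set of real points off the $x_3$-axis at which $P\ne0$ and $\nu(M_s(x))$ does not depend on $s$. Then there is a net $M$ with $\det M=P$ and the same values of $\nu$ on $\Sigma$.
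\end{lemma}

\begin{proof}
(a) Orient the curve $P=0$ on the unit sphere so that $\iota$ is smaller on its left. The antipodal map reverses both the orientation of the sphere and the jumps of $\iota$. Hence we obtain an orientation of $X_P(\mathbb R)$. Applying the Stone--Weierstrass theorem on a real affine part of $X_P$ that contains $X_P(\mathbb R)$, we find a nonzero real meromorphic $1$-form $\omega$ that is finite and positive on $X_P(\mathbb R)$.

Let $R$ be the ramification divisor of the projection $t:X_P\to\mathbb{CP}^1$. The divisor of the real function $\phi:=(1+t^2)\omega/dt$ has the form $D+\bar D-R$. Let $\cal E$ be the direct image of ${\cal O}(D)$, let $Y$ be the multiplication by $x_3$, and put
\[
b(f,f'):=\operatorname{Tr}(\phi\, f f'^{\,\sigma}),\qquad f'^{\,\sigma}(q):=\overline{f'(\bar q)}.
\]
This pairing is perfect since ${\cal O}(R)$ is the inverse different. We have obtained a Hermitian bundle whose determinant is proportional to $P$.

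Over a general real $t$, the form $b$ is the sum of the $1\times1$ forms $[\phi(q)]$ for the real points $q$ of the fiber and of hyperbolic planes for the conjugate pairs of points. When $x_3$ increases through $q$, the inertia jumps by $-\sign\phi(q)$. This sign tells whether the orientation at $q$ agrees with the direction of increasing $t$. Hence, after replacing $\omega$ by $-\omega$ if necessary, the net given by Lemma \ref{bundle} has the same jumps as $\iota$. The difference $\nu(M(x))-\iota(x)$ is constant and odd, so it is zero. Then $\det M$ is a positive multiple of $P$, and we rescale $M$.

(b) By the semialgebraic curve selection lemma and semialgebraic choice, there is a net $M(s)$ whose entries are convergent Laurent series in $s$, which has the prescribed $\nu$ on $\Sigma$ for small $s>0$, and for which $\det M(s)\to P$ as $s\to0$. Consider the projective line over the ring $\mathbb C\{s\}$ of convergent power series. It is a regular surface, and $M(s)$ defines a trivial Hermitian bundle on its generic fiber.

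Let $\cal O$ be the discrete valuation ring of the special fiber $s=0$. The characteristic polynomial of $Y$ has coefficients in $\cal O$, so there are $Y$-invariant $\cal O$-lattices. Choose one, $L$, that is maximal subject to $L\subset L^\#$, in which $L^\#$ is the dual lattice with respect to $b$. If the least $j$ with $s^jL^\#\subset L$ were at least $2$, then $L+s^{j-1}L^\#$ would contradict the maximality. Hence $sL^\#\subset L$. After adjoining $\sqrt s$, the lattice $L+\sqrt s\,L^\#$ is selfdual and $Y$-invariant.

This lattice and the bundle on the generic fiber define a reflexive sheaf, which is locally free since the surface is regular. The map $Y$ is regular and $b$ is perfect in codimension $1$, and so everywhere. The restriction to $s=0$ is a Hermitian bundle whose determinant is proportional to $P$. By continuity, it has the prescribed inertia on $\Sigma$. We apply Lemma \ref{bundle}. The factor in the determinant is positive because of the values of $\nu$, and we rescale the net.
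\end{proof}

\begin{lemma}
Theorem \ref{curves} implies Theorem \ref{main}.
\end{lemma}

\begin{proof}
Let $H_1,H_2,H_3$ be given. A small perturbation makes the determinant $P$ of their net nonsingular and transversal. Perturb $P$ further, continuing its index function, so that on each coordinate line the roots have distinct moduli, except for conjugate roots, and the nonreal roots have generic arguments. List the elementary pairs with these roots in the order of decreasing exponents. Choose the sign of each $\pm([a],[b])$ so that $\nu$ of \eqref{sum} has the same jumps as the index function. The difference of these two functions is constant and odd, so the normalized form $P$ is compatible. By Theorem \ref{curves}(a), a signed hive carries the lists.

Now let the perturbation tend to zero. Passing to a subsequence, we may assume that $\cal T$ and the labels are constant and that the lists, normalized by $|a|=1$, converge. By continuity, the direct sums of the limit lists are isospectral to the pairs \eqref{three}. The boundary slopes of the concave functions on $\cal T$ form a closed polyhedral cone, so the limit lists are carried by a signed hive.

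Conversely, let a signed hive carry the given pairs, and let $h(ne_3)=0$. Replace $h$ by $h+h_0/s$, in which $h_0$ is strictly concave, $h_0(ne_3)=0$, and $s\to\infty$. Change the arguments of the $\lambda$'s by at most $1/s$ so that the $\lambda$'s are nonreal and the family is generic. This does not affect the labels. The family is nonempty since the labels at a corner determine the same sign of the corner coefficient for both sides.

Theorem \ref{curves}(b) and Lemma \ref{nets}(a) give nets $M_s$ whose determinants are bounded and whose three pairs are isospectral to direct sums that tend to the original ones. We may assume that the determinants converge. It remains to apply Lemma \ref{nets}(b) to a set $\Sigma$ that has a point in each sector into which the roots of the limit divide the coordinate planes.
\end{proof}

\section{Construction of the scaling field}\label{s4}

Fix a generic family $\cal P$. We use the affine coordinates
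\[
x=x_1/x_3=e^{u+i\theta},\qquad y=x_2/x_3=e^{v+i\varphi},
\]
and identify $m\in\Delta$ with $(m_1,m_2)$. Denote by $X^\circ=X_P^\circ$ the part of $X_P$ in the torus; it is $X_P$ with $3n$ punctures. Let $\sigma$ be the complex conjugation. The form
\[
\eta:=u\,d\varphi-v\,d\theta
\]
satisfies $\sigma^*\eta=-\eta$ and $d\eta=\im(\frac{dx}x\wedge\frac{dy}y)$. It is closed on $X^\circ$, and its periods define a homomorphism on the lattice
\[
\Lambda:=H_1(X^\circ,\mathbb Z)/\{\gamma\,|\,\sigma\gamma=\gamma\}.
\]

Let $P$ be nonsingular. The eigenvalue $-1$ of $\sigma$ has multiplicity $g$ on $H_1(X_P)$ and multiplicity $k-1$ on the span of the loops around the punctures. Thus, $\Lambda$ has rank $N$. The periods of $\eta$ over a basis of $\Lambda$ define a map $\Pi=(\Pi_1,\dots,\Pi_N)$ from a neighborhood of $P$ in $\cal P$ to $\mathbb R^N$.

A tangent vector to $\cal P$ is a polynomial $Q(x,y)$ without constant term. It moves the curve with velocity $-(Q/P_y)\partial_y$. Hence the derivative of $\oint\eta$ along $Q$ is
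\begin{equation}\label{var}
\im\oint\omega_Q,\qquad\omega_Q:=\frac{Q\,dx}{xyP_y}.
\end{equation}
The form $\omega_Q$ has at most simple poles at the punctures. Its residues are, up to sign, the logarithmic derivatives of the roots on the coordinate lines. They are real because the arguments of these roots are fixed. If all numbers \eqref{var} vanish, then $\omega_Q$ is holomorphic and $\im\omega_Q$ is exact, and so $Q=0$.

Therefore, $\Pi$ is a system of local coordinates on the set of nonsingular forms in $\cal P$. It is defined up to $GL_N(\mathbb Z)$, so this set has the measure and the \emph{scaling field}
\[
\vol:=|d\Pi_1\cdots d\Pi_N|,\qquad E:=\sum\Pi_j\,\partial/\partial\Pi_j .
\]
The periods around the punctures are $\pm2\pi r_l$, and so
\begin{equation}\label{Er}
Er_l=r_l.
\end{equation}

We measure the size of $P$ by
\[
\mu(P):=-\frac1{2\pi}\int_Wv\,du\wedge d\theta,\qquad W:=X^\circ\cap\{0<u<1,\ v<0\}.
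\]
By Jensen's formula, $\mu(P)$ is the mean of $\log|P(x,y)/P(x,0)|$ over $0<u<1$, $v=0$. The logarithmic Mahler measure of a polynomial of bounded degree is continuous and differs from the logarithm of its norm by a bounded amount. Hence $\mu$ is continuous and
\begin{equation}\label{mahler}
\bigl|\mu(P)-\log\|P\|\bigr|\le C(1+|r(P)|).
\end{equation}

The goal of this section is the following theorem.

\begin{theorem}\label{scale}
Let $\cal R$ be a connected component of the set of mild forms in $\cal P$, and let $U$ be an open set with compact closure in $\Omega$. Write
\[
Z(\tau,a):=\{P\in{\cal R}\,|\,r(P)\in\tau U,\ \mu(P)\le a\tau\}.
\]

{\rm(a)} If $r(P)\in U$ for some $P\in\cal R$, then there are $a,\kappa>0$ such that $\vol Z(\tau,a)\ge\kappa\tau^N$ for all $\tau\ge1$.

{\rm(b)} If $Z(\tau,a)$ is nonempty for some $\tau\ge1$, then $Z(1,a+C)$ contains a nonsingular form; $C$ depends only on $n$.
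\end{theorem}

We need three lemmas. The \emph{tropical curve} $\Gamma_P\subset\mathbb R^2$ is the set of points $w$ at which $\max_m(\log|c_m|+\langle m,w\rangle)$ is attained more than once. Each of its edges $e$, bounded or not, is dual to a lattice segment in $\Delta$. Let $z_e$ be a primitive monomial in the direction of this segment. The sum of the terms of $P$ whose indices lie on the line through the segment is a monomial times a polynomial $q_e(z_e)$.

\begin{lemma}\label{tentacle}
For each point of $X^\circ$, the point $w=(u,v)$ lies within distance $C$ of an edge $e$ of $\Gamma_P$. If the distance $D$ from $w$ to the vertices of $\Gamma_P$ exceeds a constant, then $|z_e/\zeta-1|\le Ce^{-cD}$ for some root $\zeta$ of $q_e$.
\end{lemma}

\begin{proof}
At a zero of $P$, the two largest terms differ by a bounded factor, which gives the first assertion. Consider a term whose index is not on the line. The difference between the maximum and the logarithm of its modulus is a nonnegative affine function on $e$ with slope at least $c$ in absolute value. Hence this difference is at least $cD-C$ at $w$, and so $|q_e(z_e)|$ is at most $Ce^{-cD}$ times the largest term of $q_e(z_e)$. It follows that
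\[
\prod_\zeta\frac{|z_e-\zeta|}{|z_e|+|\zeta|}\le Ce^{-cD},
\]
in which the product has at most $n$ factors.
\end{proof}

\begin{lemma}\label{drift}
$|E\mu-\mu|\le C_0$ almost everywhere on $\cal P$, in which $C_0$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $\omega=f\,dx/x$ be the form \eqref{var} for the tangent vector $E$. The forms $\im\omega$ and $\eta$ have the same periods, so $\im\omega=\eta+d\psi$ for a real function $\psi$ on $X^\circ$. For fixed $x$, the derivative of $-v$ along $E$ is $\re f$. The form $\re f\,du\wedge d\theta=du\wedge\im\omega$ is integrable on $W$, locally uniformly in $P$. Differentiating under the integral sign, we obtain
\[
2\pi E\mu=\int_Wdu\wedge\im\omega=2\pi\mu+\int_Wu\,du\wedge d\varphi+\int_Wdu\wedge d\psi .
\]
The first integral on the right is bounded since the map $(u,\varphi)$ has a bounded number of isolated points in each fiber. The second is at most $\sqrt{2\pi n}\,\|d\psi\|$, in which $\|\cdot\|$ is the $L^2$-norm on $X^\circ$. It remains to bound $\|d\psi\|$.

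The form $\im\omega$ is harmonic and $*\eta=v\,du-u\,dv$, so $d{*d\psi}=2\,du\wedge dv$. In a local coordinate $z$ at a puncture, $d\psi=O(|\log|z||\,|dz|)$. Thus, integration by parts gives
\[
\|d\psi\|^2=-2\int\psi\,du\wedge dv .
\]
Let ${\cal A}\subset\mathbb R^2$ be the amoeba of $P$; i.e., the image of $X^\circ$ under $(u,v)$. Let $a(u)$ be the length of its vertical section over $u$. Almost every level set of $u$ on $X^\circ$ consists of closed curves. On each of them $\oint\psi\,dv=-\oint(v-\min v)\,d\psi$ and $0\le v-\min v\le a(u)$. By the Cauchy--Schwarz inequality,
\[
\|d\psi\|^2\le2\int a(u)\,|du\wedge d\psi|\le2\Bigl(2\pi n\int a(u)^2du\Bigr)^{1/2}\|d\psi\|.
\]

Partition $\mathbb R^2$ into unit squares $S$. The vertical sections of ${\cal A}\cap S$ have length at most $1$, and so
\[
\Bigl(\int a(u)^2du\Bigr)^{1/2}\le\sum_S\operatorname{area}({\cal A}\cap S)^{1/2}.
\]
If $S$ is at distance $D$ from the vertices of $\Gamma_P$, then by Lemma \ref{tentacle} the set ${\cal A}\cap S$ lies in a bounded number of strips of width $Ce^{-cD}$. The number of vertices is bounded, so the sum is at most $C$.
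\end{proof}

We use the word \emph{definable} for the o-minimal structure $\mathbb R_{\rm an,exp}$ \cite{DM}. Besides the standard finiteness, triangulation, and triviality theorems \cite{vdD}, we use two results.
\begin{itemize}
\item The class of finite sums of products of globally subanalytic functions and logarithms of positive such functions is closed under integration with parameters (Cluckers and Miller \cite{CM}). All these functions are definable.
\item For each continuous definable map on a compact definable set, there is a definable triangulation of the set after which the map is $C^1$ on the closed simplices (Paw\l ucki \cite{Paw}). In particular, the Stokes formula holds for pullbacks of smooth forms by such maps.
\end{itemize}

By semialgebraic triviality, the nonsingular transversal forms are divided into finitely many connected \emph{pieces}, on each of which a basis of $\Lambda$ is represented by cycles that vary continuously and semialgebraically. On these cycles, the modulus and the argument of each fixed monomial have a bounded number of intervals of monotonicity, and the argument has bounded variation. By \cite{CM}, $\Pi$ is definable on each piece and $\mu$ is definable.

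If $P$ ranges over a compact subset of $\cal P$, then by transversality we can choose the cycles in a fixed compact subset of the torus. Their lengths are then bounded. Thus, $\Pi$ is bounded and has a bounded number of isolated points in each fiber, and so compact subsets of $\cal P$ have finite volume.

The next lemma says that $E$ has no flux through the singular forms.

\begin{lemma}\label{stokes}
If $f$ is a continuous definable function with compact support in $\cal P$, then
\[
\int_{\cal R}(Ef+Nf)\,d\vol=0 .
\]
\end{lemma}

\begin{proof}
Triangulate a compact neighborhood of the support compatibly with $\cal R$, with the pieces, and with the sets of forms whose only singular points are $j$ solitary nodes, $j=0,1,\dots$ Since $\cal P$ is generic, each open $N$-simplex $S\subset\cal R$ consists of nonsingular forms. We orient it by $\Pi$.

\emph{Step 1: $\Pi$ extends continuously to the closure of $S$.} Let $P_*$ be a point of the closure. For $P\in S$ near $P_*$, the surface $X^\circ_P$ is obtained from $X^\circ_{P_*}$ by replacing a neighborhood of each singular point by its Milnor fiber. Let $F$ be the union of these fibers. Collapsing them gives a $\sigma$-equivariant exact sequence
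\begin{equation}\label{sp}
0\to H_1(F)\to H_1(X^\circ_P)\to H_1(X^\circ_{P_*})\to0 .
\end{equation}
It is exact on the left because each irreducible component of $X_{P_*}$ has a puncture, so the complement of the interior of $F$ has no compact components.

The images of our basic cycles in $H_1(X^\circ_{P_*})$ are constant on a small connected neighborhood of $P_*$ in $S$. The cycles have bounded lengths. As $P\to P_*$, they therefore subconverge to Lipschitz cycles in these homology classes, and the integrals of $\eta$ converge too. The form $\eta$ has continuous local primitives on $X^\circ_{P_*}$, so the limits depend only on the classes. Thus, the period of each class tends to the period of its image under \eqref{sp}.

Let $\beta$ be the contraction of $d\Pi_1\wedge\dots\wedge d\Pi_N$ with $E$. By the Stokes formula,
\[
\int_S(Ef+Nf)\,d\vol=\int_{\partial S}f\beta .
\]
We show that the contributions of the $(N-1)$-faces vanish or cancel. This is clear for the faces that consist of nonsingular forms.

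\emph{Step 2: faces on which there is a singular point other than a solitary node.} In this case $H_1(F)$ contains a class $\delta\ne0$ with $\sigma\delta=-\delta$. Indeed, if the point is not real, then $\sigma$ interchanges two Milnor fibers. If it is a node with real branches, then $\sigma$ reverses the vanishing circle. Any other real singular point has a Milnor fiber of positive genus \cite[\S10]{Mil}. Since $\sigma$ reverses the intersection form of this fiber, it does not act on its homology as the identity.

By \eqref{sp}, $\delta$ is nonzero in $\Lambda$ and its limit period is zero. Hence $\Pi$ maps the face into a countable union of hyperplanes through the origin. The form $\beta$ vanishes on each of them, so the face contributes zero.

\emph{Step 3: faces on which all singular points are solitary nodes.} Here $X_{P_*}$ is irreducible. Otherwise any two of its components would meet at a solitary node and would be conjugate, which gives $P_*=\pm Q\bar Q$. The nodes of an irreducible nodal curve impose independent conditions on the forms of degree $n-3$, and so on the interior coefficients of $P$. Since the face has codimension $1$, there is exactly one node.

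The forms on the face are mild, so both adjacent simplices lie in $\cal R$. The vanishing cycle $\delta$ is $\sigma$-invariant on both sides. If $\sigma\gamma-\gamma\in\mathbb Z\delta$, then $\sigma\gamma-\gamma$ is both invariant and anti-invariant, and so it is zero. Hence \eqref{sp} identifies the lattices $\Lambda$ on both sides with the lattice of $P_*$. We may therefore use the same $\Pi$ on the two sides of the face. It remains to prove that its Jacobian has the same sign on both of them.

Let $t(P)$ be the critical value of $P$ near the node. Then $dt(Q)$ is the value of $Q$ at the critical point. Choose local coordinates $t,s_2,\dots,s_N$ on $\cal P$. The intersection with $\delta$ maps $\Lambda$ onto $\mathbb Z$. Hence we can choose a basis in which $\gamma_1$ passes once through the node and $\gamma_2,\dots,\gamma_N$ avoid it.

The periods $\Pi_2,\dots,\Pi_N$ are analytic near $P_*$. If $dt(Q)=0$ at $P_*$, then the pullback of $\omega_Q$ to the normalization of $X_{P_*}$ has poles only at the punctures. The argument after \eqref{var} applies to it and shows that
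\[
J:=\det[\partial\Pi_i/\partial s_j]_{i,j=2}^N\ne0\qquad\text{at }P_*.
\]
In suitable holomorphic coordinates near the node, $P=zz'+t$ and $\omega_Q=QG\,dz/z$ with holomorphic $G$. The number $G(0)$ is nonzero and pure imaginary since the Hessian is definite. Integrating across the neck, we obtain
\[
d\Pi_1(Q)=\pm\im G(0)\,dt(Q)\log|t|+O(\|Q\|),
\]
with the same sign for $t>0$ and $t<0$. The Jacobian of $\Pi$ is therefore $\pm J\im G(0)\log|t|+O(1)$. Its sign is constant for small $t\ne0$, and so the two contributions cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scale}]
Let $\chi\ge0$ be a definable $C^1$ function with compact support in $U$. Let $\rho\ge0$ be a bounded nonincreasing definable $C^1$ function on $\mathbb R$ that vanishes for large arguments. Put
\[
f_\tau^\pm:=\chi\Bigl(\frac r\tau\Bigr)\rho\Bigl(\frac{\mu\pm C_0}\tau\Bigr),\qquad
V_\pm(\tau):=\tau^{-N}\int_{\cal R}f_\tau^\pm\,d\vol .
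\]
By \eqref{mahler}, $f^\pm_\tau$ has compact support. By Lemma \ref{stokes} and \eqref{Er},
\[
\tau^{N+1}V_\pm'(\tau)=\int_{\cal R}(\tau\partial_\tau+E)f^\pm_\tau\,d\vol
=\int_{\cal R}\chi\,\rho'\,\frac{E\mu-\mu\mp C_0}{\tau}\,d\vol .
\]
By Lemma \ref{drift}, $V_+$ is nondecreasing and $V_-$ is nonincreasing.

(a) Take $a>\mu(P)+C_0$, take $\chi$ positive at $r(P)$, and take $\rho$ positive exactly on $(-\infty,a)$. Then $V_+(\tau)\ge V_+(1)>0$, and $f^+_\tau$ vanishes on ${\cal R}\setminus Z(\tau,a)$.

(b) Let $P\in Z(\tau,a)$. Take $\chi$ positive at $r(P)/\tau$, and take $\rho$ positive exactly on $(-\infty,a+1)$. Then $V_-(1)\ge V_-(\tau)>0$, and so $Z(1,a+1+C_0)$ has positive volume.
\end{proof}

\section{Proof of Theorem \ref{curves}}\label{s5}

Let $h$ be strictly concave on an admissible triangulation $\cal T$. We say that forms $P_s\in\cal P$ make up a \emph{patchwork sequence} for $({\cal T},h)$ if there are $\tau_s\to\infty$ such that
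\begin{itemize}
\item $r(P_s)/\tau_s$ converges to a point of $\Omega$;
\item for each vertex $m$, the coefficient $c_m$ of $P_s$ has constant sign and $\tau_s^{-1}\log|c_m|\to h(m)$;
\item for each long edge $mm'$, we have $c_mc_{m'}>0$, and $c_{(m+m')/2}/\sqrt{c_mc_{m'}}$ converges to a number in $(-2,2)$.
\end{itemize}
Expanding the determinant of \eqref{sum}, we find that the boundary edges then have lengths $n_l$, that the boundary slopes of $h$ are $\lim r(P_s)/\tau_s$, and that $\sign c_{m^l}=\sign\det D_l(\mathbf 1)$.

\subsection{Index functions of patchwork sequences}

\begin{lemma}\label{patch}
Let $P_s$ be a patchwork sequence for $({\cal T},h)$. For all large $s$, the form $P_s$ is mild. It is compatible if and only if $\cal T$ has labels that satisfy Definition \ref{hive}, the second equality in \eqref{bd}, and $(-1)^{\iota(m,\mathbf 1)}=\sign c_m$.
\end{lemma}

\begin{proof}
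Let $h_0$ be strictly concave on $\cal T$ with integer values at the vertices. We join $P_s$ by a path to the form
\[
V:=\sum_{\text{vertices }m}\sign(c_m)e^{Th_0(m)}x^m,\qquad T\ge\tau_s.
\]
First we multiply the midpoint coefficients by a factor that decreases from $1$ to $0$. Then we move the logarithms of the moduli of the other coefficients linearly. At each point of this path, these logarithms are the values of $c\tau_sh_0$ plus a function that is concave on $\cal T$.

Let us prove that the whole path is mild for large $s$. Suppose that for infinitely many $s$ a form on the path has a real singular point in the torus that is not a solitary node. Rescale the variables so that this point becomes $(1,1)$, divide the form by its norm, and pass to a limit. By the strict concavity of $h_0$, the vertices whose terms survive span a face of $\cal T$. A midpoint term survives only with both ends of its edge, and then the three terms form a quadratic without real roots. The limit is singular at $(1,1)$, so the face is not a vertex or an edge.

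Up to an integer affine transformation, each triangle of $\cal T$ has the vertices $0,(p,0),(0,q)$ with $(p,q)=(1,1)$, $(2,1)$, or $(2,2)$. If $q=1$, then the limit is a nonzero multiple of $y$ plus a polynomial in $x$, and so it is nonsingular. If $p=q=2$, then it is a conic with definite quadratic part. Hence our singular points have definite Hessians for large $s$, a contradiction. The same rescaling on a coordinate line shows that all complex roots on it are simple.

By \eqref{cont}, we can replace $P_s$ by $V$. We use Viro's theorem \cite{Viro}: for large $T$, there are homeomorphisms of the closed octants $\varepsilon$ of the unit sphere onto $\Delta$, consistent on common sides and under $x\mapsto-x$, that take the curve $V=0$ to the union of those midlines of triangles that separate vertices with different signs $c_m\varepsilon^m$.

Each component of the complement of these midlines contains vertices, and they are connected in it by edges. An edge crosses the midlines once if the signs at its ends differ, and does not cross them otherwise. In particular, long edges do not cross them. Hence the values at the vertices give a bijection between the index functions of $V$ and the labelings that satisfy Definition \ref{hive} and $(-1)^{\iota(m,\mathbf 1)}=\sign c_m$.

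As $|x_j/x_i|$ increases in the quadrant $(\varepsilon_i,\varepsilon_j)$, the values of $\nu$ for \eqref{sum} run through $\nu(D_0(\varepsilon)),\nu(D_1(\varepsilon)),\dots$ with repetitions omitted. The changes in this sequence occur exactly at the boundary edges that meet the midlines. Thus, compatibility is equivalent to the second equality in \eqref{bd}.
\end{proof}

\subsection{Existence of patchwork sequences}

\begin{lemma}\label{limit}
Under the hypothesis of Theorem \ref{scale}{\rm(a)}, the component $\cal R$ contains a patchwork sequence with $r(P_s)/\tau_s\in U$.
\end{lemma}

\begin{proof}
Take $a$ from Theorem \ref{scale}(a). Consider a sequence of nonsingular forms $P\in Z(\tau,a)$ with $\tau\to\infty$; we omit its index and pass to subsequences freely. By \eqref{mahler}, we may assume that each $\tau^{-1}\log|c_m|$ has a limit in $[-\infty,\infty)$. These limits are finite at the corners. Let $h$ be their least concave majorant, let $\cal T$ be the subdivision of $\Delta$ into the domains of linearity of $h$, and let $\Gamma$ be the dual tropical curve. Since $r(P)/\tau$ stays in a compact subset of $\Omega$, the subdivision has exactly $k$ boundary vertices.

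The vertices of $\tau^{-1}\Gamma_P$ tend to vertices of $\Gamma$. Each of its edges either shrinks to a vertex or approaches an edge $e$ of $\Gamma$; in the latter case its dual segment lies in the segment dual to $e$. Let $\ell_e$ be the lattice length of the segment dual to $e$. By the Newton polygon, $q_e$ has exactly $\ell_e$ roots $\zeta$ for which $\tau^{-1}\log|\zeta|$ tends to the value on $e$ of the linear function $\log|z_e|$. This set of roots is closed under conjugation. We may assume that their arguments converge. The limits other than $0$ and $\pi$ have the form
\[
\pm\vartheta_{e1},\dots,\pm\vartheta_{ep_e},\qquad p_e\le\ell_e/2 .
\]

\emph{Step 1: the limits of the periods.} Write $w=(u,v)$ and $\Theta=(\theta,\varphi)$, so that $\eta=\det(w,d\Theta)$. Surround the points $\tau p$, for all vertices $p$ of $\Gamma$, by squares whose sides are $o(\tau)$. We let the ratio of the side to $\tau$ tend to zero so slowly that, outside the squares, each point of the amoeba is near a single edge $\tau e$ and its distance $D$ from the vertices of $\Gamma_P$ is at least $\sqrt\tau$. At such a point, $|z_e/\zeta-1|\le Ce^{-cD}$ for one of the above $\ell_e$ roots by Lemma \ref{tentacle}.

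Take a loop that is part of one of our basic cycles, and lift $\Theta$ continuously along it starting in $[0,2\pi)^2$. The lift is bounded and has bounded variation. The squares cut the loop into a bounded number of arcs. To an arc inside a square we assign the vertex $p$ of that square. To an arc near $\tau e$ we assign one of the ends $p$ of $e$. In both cases,
\begin{equation}\label{arc}
\int_{\text{arc}}\det(w-\tau p,d\Theta)=o(\tau).
\end{equation}
This is clear inside a square. Near $\tau e$, make a unimodular monomial change of coordinates so that $z_e=y$. The term with $d\theta$ then has coefficient $o(\tau)$. The term with $d\varphi$ has coefficient $O(\tau+D)$. Since $\varphi$ has a bounded number of intervals of monotonicity, its variation over the part of the arc with $j\le D\le j+1$ is at most $Ce^{-cj}$. Summing over $j\ge\sqrt\tau-1$, we get \eqref{arc}.

Let $p_1,\dots,p_q,p_{q+1}=p_1$ be the vertices assigned to the consecutive arcs, and let $\Theta_0,\dots,\Theta_q$ be the values of $\Theta$ at their ends. Summing by parts, we obtain
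\[
\frac1\tau\oint\eta=\sum_{j=1}^q\det(p_j-p_{j+1},\Theta_j)+\det(p_1,\Theta_q-\Theta_0)+o(1).
\]
Here $\Theta_q-\Theta_0\in2\pi\mathbb Z^2$. If $p_j\ne p_{j+1}$, then they are the ends of a bounded edge $e$. The $j$th summand is then, up to sign, the lattice length of $e$ times a value of $\arg z_e$ that tends to $0$ or to some $\pm\vartheta_{ei}$ modulo $\pi$. The vertices of $\Gamma$ depend linearly on $h$ when $\cal T$ is fixed.

Thus, $\Pi(P)/\tau$ is bounded. Each of its limit points is the value of one of countably many polynomial maps, which depend only on discrete data, at $h$ and at the $\vartheta_{ei}$ of the bounded edges. The number of arguments of this map is
\[
d:=\dim L+\sum_{e\text{ bounded}}p_e,
\]
in which $L$ is the space of continuous functions that are affine on the cells of $\cal T$ and vanish at $ne_3$. Denote by $\cal N\subset\mathbb R^N$ the union of the images of all these maps with $d<N$. It has measure zero.

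\emph{Step 2: if $d\ge N$, then we have a patchwork sequence.} Let $g_0$ be the number of interior vertices of $\cal T$. Then $\dim L\le k+g_0-1$, with equality only if all cells are triangles. Moreover, $p_e\le\ell_e-1$, with equality only if $\ell_e=1$, or $\ell_e=2$ and $p_e=1$. Finally,
\[
g_0+\sum_{e\text{ bounded}}(\ell_e-1)\le g,
\]
with equality only if no cell has an interior integer point. Adding these inequalities, we get $d\le k-1+g=N$.

If $d=N$, then all of them are equalities, and so $\cal T$ is an admissible triangulation. For each long edge, the two corresponding roots of $q_e$ are conjugate and their arguments stay away from $0$ and $\pi$. On the boundary, this holds by the definition of $\cal P$. The other roots of $q_e$ are exponentially larger or smaller. By Vieta's formulas, the three coefficients on the edge satisfy the last condition in the definition of a patchwork sequence. The other conditions hold for a subsequence.

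\emph{Step 3: the choice of the sequence.} There are finitely many pieces, and on each of them $\Pi$ has a bounded number of isolated points in each fiber. By Theorem \ref{scale}(a), the sets
\[
\{\Pi(P)/\tau\,|\,P\in Z(\tau,a)\text{ is nonsingular}\},\qquad\tau=1,2,\dots,
\]
have measures bounded below by a positive number. By Step 1, they lie in a fixed ball for large $\tau$. Hence the points that belong to infinitely many of them form a set of positive measure. Choose such a point $\xi\notin\cal N$ and a sequence with $\Pi(P)=\tau\xi$. Then $d\ge N$, and Step 2 applies.
\end{proof}

\subsection{Completion of the proof}

(a) Let $P\in\cal P$ be compatible, let $\cal R$ be its component in the set of mild forms, and let $U$ be a small neighborhood of $r(P)$. All forms in $\cal R$ are compatible. By Lemma \ref{limit}, $\cal R$ contains a patchwork sequence. By Lemma \ref{patch}, it gives a signed hive that carries the three lists with exponents in the closure of $U$. The exponents with which the lists can be carried form a finite union of closed polyhedral cones. Since $U$ is arbitrary, $r(P)$ belongs to this union.

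(b) Let $P_\tau\in\cal P$ be the form with $r(P_\tau)=\tau r$ whose coefficients are
\[
c_m=(-1)^{\iota(m,\mathbf 1)}e^{\tau h(m)}
\]
at the interior vertices of $\cal T$ and zero at the other interior integer points. The labels at the ends of a long edge are equal, so $P_\tau$ with $\tau\to\infty$ is a patchwork sequence. By Lemma \ref{patch}, $P_\tau$ is compatible for large $\tau$. By \eqref{mahler}, $\mu(P_\tau)\le a\tau$ with $a=C(1+\max|h|)$.

Apply Theorem \ref{scale}(b) to the component of $P_\tau$ and to an arbitrarily small neighborhood $U$ of $r$. We obtain a nonsingular compatible form $P$ with $r(P)\in U$ and $\mu(P)\le a+C$. The bound on $\log\|P\|$ follows from \eqref{mahler}. This proves Theorem \ref{curves}, and with it Theorem \ref{main}. \qed

\end{document}
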